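\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Oq}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\slC}{\mathrm{SL}_2(\mathbb{C})}
\newcommand{\pslC}{\mathrm{PSL}_2(\mathbb{C})}
\newcommand{\St}{\mathrm{St}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
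\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\MF}{MF}

\title[Cyclotomic torsion in skein modules]{A complete criterion for cyclotomic torsion in the Kauffman bracket skein module of $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the roots of unity at which the Kauffman bracket skein module of a compact oriented $3$-manifold $M$, with coefficients in $\Q[A^{\pm1}]$, has torsion. There is torsion at the roots of order $n$ if and only if the character variety of $M$ has more than half the dimension of that of $\partial M$. The relevant characters are $\slC$-characters when $4\nmid n$, and $\pslC$-characters that lift over the boundary when $4\mid n$. This removes the auxiliary hypotheses from the criteria of Belletti and Detcherry, extends them to all roots of unity, and proves their converse.
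\end{abstract}
\maketitle

\section{Introduction}

This paper is about deciding when the skein module of Przytycki and Turaev has torsion. All $3$-manifolds are compact, connected and oriented.

\begin{definition}
The Kauffman bracket skein module $\Sk(M)$ is the $\Z[A^{\pm1}]$-module spanned by isotopy classes of framed links in $M$, subject to
$$L_\times=AL_0+A^{-1}L_\infty,\qquad L\sqcup\bigcirc=\delta L,\qquad \delta=-A^2-A^{-2}.$$
We write $\Sk(M,\Q[A^{\pm1}])$ and $\Sk(M,\Q(A))$ for its extensions of scalars, and $\Sk_\zeta(M)$ for its specialization at $A=\zeta\in\C^*$.
\end{definition}

By \cite{Bul,PS00}, $\Sk_{-1}(M)$ is the ring of functions on the $\slC$-character scheme of $M$. Let $X(M)$ be the underlying variety. Let $\overline X(M)$ be the variety of those $\pslC$-characters of $M$ whose restriction to each component of $\partial M$ lifts to $\slC$. If $\partial M$ consists of $t$ tori, of surfaces of genera $k_i\ge2$ and possibly of spheres, put
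$$d(M)=\tfrac12\dim X(\partial M)=t+\sum_i(3k_i-3).$$

Problems 1.92(E)--(G) of \cite{Kirby} ask which manifolds have torsion in $\Sk(M)$, and suggest that essential surfaces are responsible for it. Belletti and Detcherry obtained the following sufficient conditions, in which $\Phi_n=\Phi_n(A)$ is the $n$-th cyclotomic polynomial.

\begin{theorem}[{\cite[Section 2]{BD24}}]\label{thm:BD}
\begin{enumerate}
\item If $M$ is closed and $\dim X(M)>0$, then $\Sk(M)$ has $\Phi_n$-torsion whenever $4\nmid n$.
\item Let $c_1,\dots,c_k$ be disjoint curves on $\partial M$ whose traces are algebraically independent on $X(M)$. If $\Sk(M,\Q(A))$ is finitely generated over $\Q(A)[c_1,\dots,c_k]$ and $\dim X(M)>k$, then $\Sk(M)$ has $(A\pm1)$-torsion.
\end{enumerate}
\end{theorem}

Recently Detcherry \cite{Det26} showed that a closed manifold with infinitely many $\pslC$-characters has $\Phi_4$-torsion. In the opposite direction, \cite[Theorem 5.4]{Perv} gives conditions, including finiteness of the character variety, under which the completion of the skein module of a closed manifold at the classical point is free. We prove a necessary and sufficient condition, valid for every $M$ and every $n$.

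\begin{theorem}\label{thm:main}
Let $M$ be a compact connected oriented $3$-manifold and let $n\ge1$. Then $\Sk(M,\Q[A^{\pm1}])$ has $\Phi_n$-torsion if and only if
$$\dim X(M)>d(M)\quad\text{when }4\nmid n,\qquad\qquad \dim\overline X(M)>d(M)\quad\text{when }4\mid n.$$
\end{theorem}

When the condition holds, clearing denominators gives $\Phi_n$-torsion in $\Sk(M)$ itself. Since $X(M)\to\overline X(M)$ has finite fibers, we get at once:

\begin{corollary}
The set of $n$ such that $\Sk(M,\Q[A^{\pm1}])$ has $\Phi_n$-torsion is empty, or consists of the multiples of $4$, or contains every $n$. For closed $M$, it is empty exactly when $M$ has finitely many $\pslC$-characters, and it contains every $n$ exactly when $X(M)$ is infinite.
\end{corollary}

For example, $L(p,1)\#\mathbb{RP}^3$ falls in the second case for all $p\ge2$. The torsion elements that \cite{BD24} finds in Seifert manifolds and from incompressible tori are non-zero in $\Sk_{-1}(M)$, so all those manifolds fall in the third case.

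Theorem \ref{thm:main} concerns the skein module itself and not a completion, so it also excludes divisible torsion. It makes no claim about torsion by integers, or about values of $A$ that are not roots of unity.

To produce torsion we compare the generic and the specialized skein modules, as in \cite{BD24}. A bound on growth, in the spirit of \cite{BD25,JR}, replaces the finiteness theorem of \cite{GuJS}. To exclude torsion we extend the handle slide presentation to a finite complex (compare the derived skein modules of \cite{Bai}) and study its first homology. The tools are weights on local cohomology, as in \cite{VdB,Tel}, and matrix factorizations \cite{Eis}.

\textbf{Structure of the paper:} Section \ref{sec:stated} collects what we need about stated skein modules, and Section \ref{sec:complex} constructs the complex. Section \ref{sec:large} proves that a large character variety gives torsion. The converse is proved in Section \ref{sec:genus} when $\partial M$ has a component of genus at least $2$, and in Section \ref{sec:toral} when $\partial M$ is empty or a union of tori.

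\section{Stated skein modules at a root of unity}\label{sec:stated}

Capping boundary spheres changes nothing in Theorem \ref{thm:main}, so we assume that $\partial M$ has none. Let $\zeta$ have order $n$. By the symmetry $A\mapsto-A$ of \cite{Bar}, we may assume that $n$ is odd or divisible by $4$. We put $G=\slC$ in the first case and $G=\pslC$ in the second, with diagonal torus $\TT$ and Lie algebra $\g$. Let $\Rep(M)\subset\Hom(\pi_1M,G)$ be the open and closed subscheme of representations that lift to $\slC$ over each boundary component, and let $X_G(M)=\Rep(M)/\!/G$.

Fix $\zeta^{1/2}$, of odd order if $n$ is odd. Let $R$ be the local ring of $\C[A^{\pm1/2}]$ at $\zeta^{1/2}$, with uniformizer $h$ and fraction field $\F$. A subscript $\zeta$ means reduction modulo $h$. We must show that $\Sk_R(M)=\Sk(M)\otimes R$ has torsion if and only if $\dim X_G(M)>d(M)$.

We put $q=A^2$ and let $N$ be the order of $\zeta^4$. The Chebyshev polynomials satisfy
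\begin{equation}\label{eq:cheb}
T_N(x)^2-4=(x^2-4)S_{N-1}(x)^2 .
\end{equation}
Homological degree $j$ is cohomological degree $-j$, and $\RG_Z$ is local cohomology along $Z$. We often use the following \emph{depth estimate}. Take a complex of maximal Cohen--Macaulay (MCM) sheaves in homological degrees $[0,\ell]$, exact outside a closed set $Z'$. Then its image under $\RG_Z$ has cohomology only in degrees $\ge\operatorname{codim}(Z\cap Z')-\ell$. In particular, if $\operatorname{codim}Z'\ge\ell$, the complex has homology only in degree $0$.

\subsection{The quantum group}
Let $\Oq=\Oq_q(\mathrm{SL}_2)$ over $R$, with generators $x_{ij}$, and let $U=\Hom_R(\Oq,R)$. A \emph{$U$-module} always means an $\Oq$-comodule. A superscript $+$ denotes the kernel of a counit. The standard module $V$ has weights $\pm\frac12$, and $K\in U$ acts by $q^{2w}$ in weight $w$. The following facts are standard \cite{APW,Neg}.

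\smallskip
(Q1) The elements $K$, $(q-q^{-1})E$ and $(q-q^{-1})F$ generate a finite-dimensional normal Hopf subalgebra $\uu\subset U_\zeta$, with a two-sided integral $\Lambda$ that is invariant under the adjoint action. The $U_\zeta$-modules on which $\uu$ acts trivially are the rational $G$-modules, with weights multiplied by $N$. They have trivial double braiding with all modules. Their coefficients form a subalgebra $\C[G]\subset\Oq_\zeta$, over which $\Oq_\zeta$ is finite projective, with fiber $\uu^*$ at $1\in G$. Where $x_{22}$ is invertible, a basis is given by $x_{12}^ix_{21}^jx_{22}^l$ with $0\le i,j<N$ and $0\le l<\operatorname{ord}(\zeta^2)$. The adjoint weights of this basis range from $1-N$ to $N-1$.

(Q2) The module $\St=S^{N-1}V$ is projective over $\uu$. The indecomposable projective $U_\zeta$-modules are summands of tensor powers of $V$. The projective cover $P$ of the trivial module is also its projective cover over $\uu$, and its weights range from $1-N$ to $N-1$. The exact functor $\Pi=\Hom_\uu(P,-)$ takes $U_\zeta$-modules to $G$-modules. It is given by applying an idempotent of $\uu$ of weight $0$. We have $(\Pi X)^G=0$ if and only if $X$ has no trivial composition factor.

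\subsection{Stated skein modules}
For a manifold $M$ with one marked interval in its boundary, let $\T(M)$ be its stated skein module over $R$. If $p$ is an even set of framed boundary points, $\T(M;p)$ and $\Sk_R(M;p)$ are the versions with additional unstated endpoints at $p$. For a marked surface $F$, let $\T(F)$ be the algebra $\T(F\times I)$. We use the following known properties.

\smallskip
(S1) \cite{CL,KM} The module $\T(M)$ is a $U$-module with integer weights, and $\T(M;p)\cong\T(M)\otimes V^{\otimes|p|}$. Boundary sum at the markings gives the braided tensor product. Gluing along a marked surface $F$ gives the tensor product over $\T(F)$. If $F$ is a disk with $m$ bands, then $\T(F)\cong\Oq^{\otimes m}$ with the adjoint action. At $A^{1/2}=1$, a spin structure identifies the stated module with $\C[\Hom(\pi_1M,\slC)]$.

(S2) \cite{BL,Wang} Elements of $\Oq$ can be placed on framed arcs, and the coproduct corresponds to concatenation. Those of $\C[G]$ pass through all strands and do not see the framing; for odd $n$ a spin structure fixes the signs. Hence $\T_\zeta(M;p)$ is a $U$-equivariant module over $\C[\Hom(\pi_1M,G)]$. This structure is compatible with (S1), with embeddings and with gluing of tangles. For a knot $c$, the function $(\Tr\rho(c))^2$ acts by inserting $T_N(c)^2$. For odd $n$, inserting $T_N(c)$ is the action of $\pm\Tr\rho(c)$. A subscript $\rho$ will denote the fiber at $\rho$.

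(S3) \cite{CL,GaJS} The algebra $\B$ of the annulus is a braided Hopf algebra with underlying coalgebra $\Oq$. An element $y\in\B$ encircling some strands acts on them by $\phi(y)$, where $\phi:\B\to U$ is the Drinfeld map given by the double braiding. This is an equivariant algebra map, whose image is generated by $K^{-1}$, $(q-q^{-1})K^{-1}E$, $(q-q^{-1})F$ and the Casimir element. By (Q1) and a dimension count, it induces an isomorphism from $L=\B_\zeta/\C[G]^+\B_\zeta$ to $\uu$. Finally, let $F$ have one boundary component, and let $\B$ map to $\T(F)$ as its collar. The quantum moment map identity gives
\begin{equation}\label{eq:moment}
yx-\phi(y)\cdot x\in\T(F)\B^+\qquad(y\in\B,\ x\in\T(F)).
\end{equation}

\begin{lemma}\label{lem:handlebody}
Let $H$ be a handlebody of genus $g$, and let $Y=\Rep(H)=G^g$.
\begin{enumerate}
\item We have $\Sk_R(H;p)=\T(H;p)^U$, and the same holds at $\zeta$. Moreover $H^{>0}(U_\zeta,\T_\zeta(H;p))=0$.
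\item Over a neighborhood of any non-central character, $\T_\zeta(H;p)$ is projective over $\C[Y]\otimes\uu$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write $H=F\times I$ and filter $\T(F)$ by the number $j$ of endpoints. By the basis theorem \cite{CL}, the $j$-th quotient has one copy of the dual Weyl module $S^jV$ for each simple diagram with $j$ endpoints. The module $S^jV\otimes V^{\otimes|p|}$ has a good filtration, hence no higher cohomology. Its invariants have as a basis the Temperley--Lieb diagrams from $|p|$ to $j$ points with $j$ through strands. Composing these with the simple diagrams gives exactly the basis of crossingless diagrams of $\Sk_R(H;p)$.

(2) If the generators $a_i$ of $\pi_1H$ and all the $a_ia_j^{\pm1}$ have trace $\pm2$, then up to sign the $a_i$ are commuting unipotents, and the character is central. So there is a simple closed curve $c\subset\partial H$ of trace $\ne\pm2$. By \eqref{eq:cheb}, the operator $S_{N-1}(c)$ is invertible near our character. It factors through $\T_\zeta(H;p)\otimes\St\otimes\St$, which is projective.
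\end{proof}

\begin{lemma}\label{lem:lift}
The module $\T_\zeta(M)$ is supported on $\Rep(M)$.
\end{lemma}
\begin{proof}
Assume $4\mid n$. Let $F$ be a boundary component and $F^\circ$ the complement of a disk in $F$. Let $\mu$ be the holonomy along $\partial F^\circ$, computed in $\slC$ as a product of commutators. The invariant function $e=(2-\Tr\mu)/4$ is given by a closed skein in $F^\circ\times I$. In $\Sk_\zeta(F\times I)$ we have $16e(1-e)=4-T_N(\delta)^2=0$. This algebra is a domain \cite{PS19}, and $e$ acts by zero on the module of a handlebody. So $e=0$ in it, whereas the function $e$ equals $1$ on representations that do not lift over $F$.
\end{proof}

\subsection{Fibers of the algebra of a surface}
Let $\Sigma^\circ$ be $\partial H$ minus a disk, and let $D=\T(\Sigma^\circ)$. Then $D_\zeta$ is a vector bundle of algebras over $G^{2g}$. Let $\mu:G^{2g}\to\slC$ be the product of commutators. For odd $n$ the next result is due to Ganev, Jordan and Safronov \cite{GaJS}. We give a proof that works for all $n$.

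\begin{proposition}\label{prop:azumaya}
The fiber $D_\rho$ is a matrix algebra if $\rho$ is central, or if $g\ge3$ and $\mu(\rho)=1$. If moreover $\rho\in\Rep(H)$, its simple module is $\T_\zeta(H)_\rho$.
\end{proposition}
\begin{proof}
At $\rho=1$ we have $\T_\zeta(H)_1=L^{\otimes g}$, and $D_1$ contains the right multiplications of this algebra. Place $\phi^{-1}(\Lambda)\in L$ on the $i$-th meridian. It acts on the $i$-th factor $L=\uu^*$ by $x\mapsto x(\Lambda)1$. The form $x\mapsto x(\Lambda)$ is an invariant integral of the finite-dimensional braided Hopf algebra $L$, so it is a Frobenius form \cite{BKLT}. Its tensor power is then a Frobenius form on $L^{\otimes g}$. Hence every non-zero submodule contains the empty skein, which is a generator. So $L^{\otimes g}$ is simple. As $\dim D_1=(\dim L)^{2g}$, the algebra $D_1$ is its endomorphism algebra. Twisting by $H^1(\Sigma^\circ;\Z/2)$ gives the other central points.

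Now pull the discriminant of the trace form of $D_\zeta$ back to $\slC^{2g}$. This gives a function defined up to a constant. The mapping class group of $\Sigma^\circ$ acts through automorphisms of $D_\zeta$ and is perfect for $g\ge3$, so it fixes this function. Restrict the function to the irreducible variety $\mu^{-1}(1)$. Point pushing conjugates $\rho$ by the elements of its image, which is generically Zariski dense. So the restriction is a function on $X(\partial H)$. Such functions have the multicurves as a basis \cite{PS19}, and non-empty multicurves have infinite orbits. So the restriction is constant, and it is non-zero at $1$.

Thus all fibers over $\mu^{-1}(1)$ are semisimple, and by connectedness they are isomorphic. The last claim follows by comparing dimensions.
\end{proof}

\section{Resolving the handle slide relations}\label{sec:complex}

For a subsurface $F\subset\partial M$, a tangle in $F\times I$ from $p$ to $p'$ induces a map $\T(M;p)\to\T(M;p')$. So a complex of such tangles can be evaluated on $M$. On $F\times I$ it gives a complex of free $\T(F)$-modules. After joining $F$ to the marking by a path, its value on $M$ is obtained from this one by tensoring with $\T(M)$.

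\subsection{The case of an annulus}
Let $\alpha$ be the core of an annulus, and let $p$ consist of two antipodal points of $\alpha$. Draw tangles on the cylinder $\alpha\times I$. The two halves of $\alpha$ give cups $\cup_1,\cup_2$ and caps $\cap_1,\cap_2$. The half turn $\varrho:p\to p$ exchanges the two cups, and also the two caps. We get a complex in degrees $3,2,1,0$:
\begin{equation}\label{eq:annulus}
\varnothing\xrightarrow{\ \cup_1-\cup_2\ }p\xrightarrow{\ 1+\varrho\ }p\xrightarrow{\ \cap_1-\cap_2\ }\varnothing .
\end{equation}
The image of the last map is spanned by the handle slide relations for $\alpha$. So $H_0$ is the module of the manifold with a $2$-handle attached along $\alpha$ \cite{HP}.

\begin{lemma}\label{lem:annulus}
At $\zeta$, the value of \eqref{eq:annulus} on the thickened annulus is a free resolution of $\C$ over $\B_\zeta$. In particular it is split exact where $\rho(\alpha)\ne1$.
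\end{lemma}
\begin{proof}
By (Q2) it suffices to check exactness after applying $\Hom_U(V^{\otimes k},-)$ for all even $k$. By Lemma \ref{lem:handlebody}, the terms then have bases of crossingless diagrams on the cylinder with $k$ points at the bottom.

The diagrams without through strands span a subcomplex. It is a sum of copies of the resolution
$$\C[\alpha]\to\C[\alpha]^2\to\C[\alpha]^2\to\C[\alpha]$$
of $\C[\alpha]/(\alpha-\delta)$. Closing the top of the cylinder by a disk, we see that there is one copy for each planar matching of the $k$ points with a chosen complementary region.

The quotient complex is multiplication by $1+\varrho$ on a free $\C[\varrho^{\pm1}]$-module. This module has one generator for each planar matching with a chosen chord. The connecting map sends a chord to the difference of the two adjacent regions. It is injective, because the regions and chords of a matching form a tree.
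\end{proof}

\subsection{The case of a one-holed torus}
When $\alpha$ bounds a one-holed torus $F$, a shorter complex is needed. Take a theta graph spine of $F$, with vertex set $p$ and edges $e_1,e_2,e_3$, which we regard as cups. Its complement is a hexagon with a hole. Let $c_1,c_2$ be caps that join two opposite corners, agree near their ends, and pass on either side of the hole. The closed curves $c_1\cup e_i$ and $c_2\cup e_i$ are simple and essential with the same slope, so they are isotopic in $F$. We get a complex in degrees $2,1,0$:
\begin{equation}\label{eq:torus}
\varnothing^{\oplus3}\xrightarrow{\ (e_1,e_2,e_3)\ }p\xrightarrow{\ c_1-c_2\ }\varnothing .
\end{equation}
Up to an invertible braid, $c_1-c_2$ is the last map of \eqref{eq:annulus} for $\alpha=\partial F$.

\begin{lemma}\label{lem:torus}
At $\zeta$, the value of \eqref{eq:torus} on $F\times I$ is a free resolution of $\mathcal N=\T_\zeta(T^2\times I)$.
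\end{lemma}
\begin{proof}
The locus $\rho(\alpha)=1$ has codimension $2$ in $G^2$. By the depth estimate it suffices to prove that the fiber of the complex is exact when $\rho(\alpha)\ne1$. Its last map is onto by Lemma \ref{lem:annulus}, and its terms have dimensions in the ratio $3:4:1$. So we need only show that the first map is injective.

Suppose that $\sum e_i(x_i)=0$. Rotate a neighborhood of the curve $e_1\cup e_2$ once along itself. The resulting braid fixes $e_1$ and $e_2$. It sends $e_3$ to an arc $e_3'$ that passes on the other side of the hole. Hence $(e_3'-e_3)(x_3)=0$. Up to an invertible braid, $e_3'-e_3$ is the first map of \eqref{eq:annulus}, so $x_3=0$ by Lemma \ref{lem:annulus}. In the same way $x_1=x_2=0$.
\end{proof}

\subsection{The complex of a Heegaard splitting}\label{sec:heegaard}
Let $M_0$ be either $M$ marked on a boundary component of genus at least $2$, or $M$ minus a ball, marked on the new sphere. A Heegaard splitting presents $M_0$ as a handlebody $H$ of genus $g\ge3$ with $2$-handles attached. Some attaching curves cut off from $\partial H$ disjoint punctured copies of the unmarked boundary components. The others are non-separating and lie outside these copies.

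We use \eqref{eq:torus} for the $t$ curves that cut off tori, and \eqref{eq:annulus} for the remaining $s$ curves. These complexes lie in disjoint subsurfaces. Let $C$ be the value on $H$ of their total complex. It lies in degrees $[0,\ell]$, where
$$\ell=2t+3s,\qquad\text{and we put}\qquad r=g-t-s=1-\chi(M_0).$$

When the marking is on a sphere, attaching the same handles to $\Sigma^\circ\times I$ gives the compression body $W$ of the splitting of $M$. There are a right ideal $J_H$ and a left ideal $J_W$ with
$$\T(H)=D/J_H,\qquad\T(W)=D/J_W,\qquad\T(M_0)=D/(J_H+J_W).$$
Since $\partial\Sigma^\circ$ bounds a disk on both sides, $\B^+$ lies in both ideals. So \eqref{eq:moment} gives
\begin{equation}\label{eq:transparent}
\phi(\B^+)\cdot\T(M_0)=0 .
\end{equation}
The variety $\Rep(W)$ is a product of copies of $G$ and of varieties of liftable representations of closed surfaces. It is irreducible of dimension $6g-\ell=3g+d(M)$; see \cite{RBC}.

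\begin{proposition}\label{prop:complex}
\begin{enumerate}
\item We have $H_0(C)=\T(M_0)$ and $H_0(C^U)=\Sk_R(M)$. The complex $C^U$ is free over $R$, with reduction $C_\zeta^U\simeq\RG(U_\zeta,C_\zeta)$.
\item $C_\zeta$ is a complex of vector bundles on $Y=G^g$, exact outside $\Rep(M)$.
\item If the marking is on a sphere, then $\T(W)$ is torsion-free. The $D_\zeta$-module $\T_\zeta(W)$ has projective dimension at most $\ell$ and support $\Rep(W)$. The complex $C_\zeta$ computes $\Tor^{D_\zeta}_*(\T_\zeta(H),\T_\zeta(W))$.
\item If $M$ is a rational homology sphere, then $\Sk_\zeta(M)\to\T_\zeta(M_0)^U$ is an isomorphism near the central characters.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (1) follows from Lemma \ref{lem:handlebody}. By Lemmas \ref{lem:annulus} and \ref{lem:torus}, the complex of a handle is split exact where $\rho$ does not extend over it. Consider a handle that cuts off a punctured copy $F^\circ$ of a boundary component $F$. Its complex, evaluated on $F^\circ\times I$, resolves $\T_\zeta(F\times I)$. This is Lemma \ref{lem:torus} in genus one, and the depth estimate otherwise. By Lemma \ref{lem:lift} it is also split exact where $\rho$ does not lift over $F$. This proves (2).

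Likewise, the total complex evaluated on $\Sigma^\circ\times I$ is exact at $\zeta$ outside $\Rep(W)$, which has codimension $\ell$. So it is a free resolution of $\T_\zeta(W)$. The vanishing of its first homology shows that $\T(W)$ is torsion-free. The module $\T_\zeta(W)$ surjects onto the module of a handlebody, so it is non-zero. Its support has pure codimension $\ell$, and (3) follows.

In (4), the central representations are isolated in $\Rep(M)$ and $\ell=3g$. So near them $C_\zeta$ resolves $\T_\zeta(M_0)$, and (1) applies.
\end{proof}

We shall use two charts. Let $Y_0\subset Y$ be the open set where the lower right entries of all the generators are non-zero. Then $Y_0\cong\TT^g\times\C^g\times\C^g$, with off-diagonal coordinates $z_j^\pm$ of weight $\pm N$. By (Q1), the terms of $C_\zeta$ have homogeneous bases over $Y_0$, with weights of absolute value at most
\begin{equation}\label{eq:weights}
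g(N-1)+t+s=gN-r .
\end{equation}
Let $Y_1\subset Y_0$ be the locus where the first generator is diagonal and non-central. After renumbering the generators, $Y_1$ is a slice at any given non-central diagonal representation $\rho$. The stabilizer of $\rho$ is $\TT$ or its normalizer. Let $\mathcal E$ be a complex of $G$-equivariant vector bundles on $Y$. By Luna's slice theorem, near the character of $\rho$ the complex $\mathcal E^G$ is \'etale locally a direct summand of $(\mathcal E|_{Y_1})^\TT$.

\section{Large character varieties produce torsion}\label{sec:large}

In this section the marking is on a sphere, and $d=d(M)$.

\subsection{Growth of the generic skein module}
Write $\Sigma^\circ$ as a boundary sum of punctured copies of the components of $\partial M$ and of one-holed tori, each torus containing one non-separating attaching curve. Give each piece its standard bands. Let $D_{\le m}$ be the span of the diagrams that run through the bands at most $m$ times. This is a multiplicative filtration, defined over $\C[A^{\pm1/2}]$ and with free quotients.

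\begin{lemma}\label{lem:growthW}
The image of $D_{\le m}$ in $\T(W)\otimes\F$ spans a space of dimension $O(m^{3g+d})$.
\end{lemma}
\begin{proof}
At $A^{1/2}=1$, the associated graded algebra is the ring of functions on $2g$-tuples of singular $2\times2$ matrices. By semicontinuity of rank in each degree, it suffices to find handle slide relations whose leading terms at $A^{1/2}=1$ cut out a set of codimension at least $\ell$. We treat each piece separately. A non-separating handle forces one matrix to vanish, which has codimension $3$.

Consider a piece of genus $k$. Write a cyclic permutation of its relator, of length $4k$, as $w_1w_2$. Sliding an arc over the handle gives relations of degree $\max(|w_1|,|w_2|)$ that specialize to $w_1=w_2^{-1}$.

We may assume that no matrix vanishes. Each matrix is then the tensor product of two non-zero vectors, one for each end of its band. Each of the $4k$ corners of the relator carries the determinant of the vectors at two adjacent band ends. The leading term of a subword is a non-zero matrix times the product of the determinants at its interior corners. The vanishing of any three determinants imposes independent conditions.

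The subwords of length $2k+1$ force a zero among any $2k$ consecutive corners. So at least two determinants vanish, which settles $k=1$. If exactly two vanish, they sit at opposite corners. For $k\ge2$, cut the relator at these corners. The resulting equation is not identically satisfied on this irreducible locus of codimension $2$: one more zero in $w_1$ kills one side and not the other. So the codimension is at least $3$.
\end{proof}

\begin{proposition}\label{prop:growth}
The image of $D_{\le m}$ in $\T(M_0)\otimes\F$ spans a space of dimension $O(m^d)$.
\end{proposition}
\begin{proof}
Work over $\F$. The subalgebra of $D$ given by a planar spine of $H$ maps isomorphically to
$$\T(H)=\bigoplus_{c}\ \bigotimes_{i=1}^g\operatorname{End}(S^{c_i}V).$$
Let $\mathcal L_m$ be the part with all $c_i\le m$. Its dimension grows like $m^{3g}$. The $i$-th meridian acts by $-q^{c_i+1}-q^{-c_i-1}$. So some polynomial $\pi_m$ in the meridians, of degree $O(m)$, projects $\mathcal L_{2m}$ onto $\F\varnothing$.

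The pairing $(e,a)\mapsto ea\pi_m\in\F\varnothing$ on $\mathcal L_m$ is non-degenerate. Indeed, different summands are orthogonal, and on one summand it is a composite of braidings and duality pairings. Choose dual bases $(e_j)$ and $(a_j)$.

Let $x_1,\dots,x_\nu\in D_{\le m}$ be independent in $\T(M_0)=\T(H)\otimes_D\T(W)$. Tensoring with the $e_j$ shows that the elements $a_j\pi_mx_i$ are independent in $\T(W)$. They have degree $O(m)$. By Lemma \ref{lem:growthW}, $\nu m^{3g}=O(m^{3g+d})$.
\end{proof}

\subsection{The support of the specialized skein module}
The space $\Sk_\zeta(M)=H_0(C^U_\zeta)$ is a finitely generated $\C[Y]^G$-module. For closed manifolds, the next result should be compared with \cite{Kor} for odd $n$ and with \cite{Det26} for $n=4$.

\begin{proposition}\label{prop:support}
The support of $\Sk_\zeta(M)$ contains every positive-dimensional component of $X_G(M)$.
\end{proposition}
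\begin{proof}
On projective $\uu$-modules, $\Lambda$ identifies coinvariants with invariants, and taking coinvariants is right exact. So Lemma \ref{lem:handlebody}(2) and \eqref{eq:transparent} give
\begin{equation}\label{eq:noncentral}
\Sk_\zeta(M)\cong\T_\zeta(M_0)^G\quad\text{near non-central characters.}
\end{equation}
By Propositions \ref{prop:azumaya} and \ref{prop:complex}(3), the fiber $\T_\zeta(M_0)_\rho$ is non-zero for all $\rho\in\Rep(M)$. It is a line if $M$ is closed. It suffices to show that, for a dense set of closed orbits in the given component, the centralizer $\Gamma$ of $\rho$ fixes a non-zero vector of this fiber.

The center of $G$ acts trivially, since all weights are integers. So we may assume that the component consists of diagonal characters or, if $G=\pslC$, of characters with values in $\TT\rtimes\Z/2$. For a fixed map to $\Z/2$, such representations form a diagonalizable group of cocycles, in which torsion points are dense. So we may assume that the image $\Delta$ of $\rho$ is finite cyclic or dihedral.

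\emph{Reduction to closed manifolds.} The restriction of $\rho$ to a boundary component extends over a handlebody. To see this, choose standard generators $a_i,b_i$ so that $\rho$ sends all of them, except perhaps $a_1$, into $\TT$. On each one-holed torus with image in $\TT$, the Euclidean algorithm lets us assume that $\rho(b_i)=1$. If $\rho(a_1)\notin\TT$, liftability says that lifts of $\rho(a_1)$ and $\rho(b_1)$ commute, which forces $\rho(b_1)=1$. Filling in these handlebodies gives a $\Gamma$-equivariant surjection on fibers. As $\Gamma$ is reductive, we may assume that $M$ is closed.

\emph{Bordism invariance.} For any closed $M$ and any $\rho:\pi_1M\to\Delta$, let $\kappa(M,\rho)$ be the character of $\Gamma$ on the line $\T_\zeta(M_0)_\rho$. By (S1) it is multiplicative under connected sum.

It is also unchanged by surgery on a knot in the kernel of $\rho$. Indeed, take the knot as the core of the first handle of $H$. Then $\rho$ is trivial on the corresponding one-holed torus $F$, and surgery replaces one solid torus bounded by $F$ with another. By Proposition \ref{prop:azumaya}, the fibers at $1$ of their modules are simple over the matrix algebra $\T_\zeta(F)_1$. The homomorphisms between them form a one-dimensional $U_\zeta$-module, which must be trivial. So the two fibers are equivariantly isomorphic, and hence so are the two lines.

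Two bordant pairs with surjective $\rho$ differ by such surgeries. This is because a $1$-handle at either end of a bordism can be traded for a $2$-handle, by surgering a circle of trivial holonomy that runs over it once. After adding a fixed surjective summand to all pairs, we see that $\kappa$ is a homomorphism on $\Omega_3(B\Delta)=H_3(\Delta)$.

This group is generated by lens spaces. For $\Delta=\Z/m\rtimes\Z/2$, comparing Lyndon--Hochschild--Serre spectral sequences shows that it is generated by the images of $H_3(\Z/m)$ and of $H_3(\Z\rtimes\Z/2)=H_3(\Z/2*\Z/2)$.

\emph{Lens spaces.} If $M$ is a lens space of order $m$, then $\dim\Sk_\zeta(M)=\lfloor m/2\rfloor+1$ by \cite{HP}. This is also the number of points of $X_G(M)$. The scheme $\Rep(M)$ is a reduced union of closed orbits. By \eqref{eq:noncentral} and Proposition \ref{prop:complex}(4), each orbit contributes the invariants of its stabilizer in a line. So all stabilizers act trivially, and $\kappa=1$.
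\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, existence of torsion]
Assume that $\dim X_G(M)>d$. By Proposition \ref{prop:support}, there are $y\in\Sk_\zeta(M)$ and $f_0,\dots,f_d\in\C[Y]^G$ such that the elements $f_0^{m_0}\cdots f_d^{m_d}y$ are linearly independent. Lift $y$ and the $f_i$ to closed skeins in $D$. The products with all $m_i\le m$ have degree $O(m)$.

If $\Sk_R(M)$ were torsion-free, these $(m+1)^{d+1}$ products would be independent over $\F$, since we could divide a relation by a power of $h$ and reduce it. By complete reducibility, $\Sk_R(M)\otimes\F$ embeds in $\T(M_0)\otimes\F$. This contradicts Proposition \ref{prop:growth}.
\end{proof}

\section{Manifolds with a boundary component of genus at least two}\label{sec:genus}

From now on we assume that $\dim X_G(M)\le d=d(M)$. The diagonal representations give $b_1(M)\le d$. Up to sign, a representation with central character takes values in a unipotent subgroup. These representations therefore form a set of dimension at most $d+1$.

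\begin{proposition}\label{prop:genus}
If $\partial M$ has a component of genus at least $2$, then $\Sk_R(M)$ is torsion-free.
\end{proposition}
\begin{proof}
Put the marking on that component. Then $r\ge2$ and $d=t+3(r-1)$, so $\ell=3g-3-d$. It suffices to prove that $H_j(C_\zeta^U)=0$ for $j>0$.

We claim that the terms of $C^U_\zeta=(C_\zeta^\uu)^G$ are MCM on the non-central part of $Y/\!/G$. There, by Lemma \ref{lem:handlebody}(2), the terms of $C_\zeta^\uu$ are equivariant vector bundles, and their fibers are the $\uu$-invariants of the fibers of $C_\zeta$. At irreducible characters the stabilizers are finite, and the claim is clear.

At a diagonal representation, suppose that an invariant in the fiber has weight $wN$. By projectivity, the fiber contains a copy of $P$ shifted by $wN$. So \eqref{eq:weights} gives
$$|w|N+N-1\le gN-r,\qquad\text{whence}\qquad|w|<g-1 .$$
The slice $Y_1$ has $g-1$ coordinates of each of the weights $\pm N$. For $|w|<g-1$, its functions of weight $wN$ form an MCM module over those of weight $0$ \cite{VdB}; this is the vanishing of the intermediate cohomology of $\mathcal O(i+w,i)$ on $\mathbb P^{g-2}\times\mathbb P^{g-2}$. The claim follows.

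The variety $X_G(M)$ has codimension at least $\ell$ in $Y/\!/G$. By the depth estimate, $H_j(C^U_\zeta)$ for $j>0$ is supported on the set $Z$ of central characters. Let $\widetilde Z\subset Y$ be its preimage. Then
$$H_j(C_\zeta^U)=H^{-j}\bigl(\RG_ZC^U_\zeta\bigr)=H^{-j}\bigl(\RG(U_\zeta,\RG_{\widetilde Z}C_\zeta)\bigr).$$
Now $\widetilde Z\cap\Rep(M)$ has codimension at least $3g-d-1\ge\ell$ in $Y$. So $\RG_{\widetilde Z}C_\zeta$ has no cohomology in negative degrees, and neither do its derived invariants.
\end{proof}

\section{Manifolds with empty or toral boundary}\label{sec:toral}

Assume now that $\partial M$ consists of $t\ge0$ tori, and put the marking on a sphere. Then $g=t+s$, $\ell=3g-t$ and $b_1(M)=d=t$. In this case $H_1(C_\zeta)$ need not vanish, because the sphere creates syzygies. We show that they account for all its trivial composition factors, and then that they cause no torsion.

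\subsection{The module of the thickened torus}
The variety $\Rep(T^2\times I)$ is smooth away from the central representations. Near a central one, it is defined by $x\times y=0$, where $x,y\in\g\cong\C^3$ are the traceless parts of the generators. This is a normal determinantal variety. In the ambient ring $Q$, its ring of functions $O$ has the resolution
\begin{equation}\label{eq:HB}
Q^2\xrightarrow{\ (x,y)\ }Q^3\xrightarrow{\ x\times y\ }Q .
\end{equation}
The dual complex resolves the canonical module $\omega$. By Lemma \ref{lem:torus}, $\mathcal N$ is MCM on this variety, so it is locally free at the smooth points.

\begin{lemma}\label{lem:N}
The completion of $\mathcal N$ at a central representation is a sum of copies of those of $O$ and $\omega$.
\end{lemma}
\begin{proof}
Let $F$ be the one-holed torus. By twisting, we may take the trivial representation. By \eqref{eq:torus}, for $i=0,2$ the space $\Tor_i^Q(\mathcal N,\C)$ is a graded subquotient of a sum of copies of $\T_\zeta(F)_1=\operatorname{End}(L)$. So it is a sum of copies of $L$, with weights shifted by integers of absolute value less than $N$.

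By \eqref{eq:moment}, $K$ acts on $\mathcal N$ and on $L$ through the same element of $\T_\zeta(F)$. So the shifts are multiples of $N$, and hence zero. Put $\mathcal M=\Pi\mathcal N$. We conclude that $G$ acts trivially on $\Tor^Q_0(\mathcal M,\C)$ and $\Tor^Q_2(\mathcal M,\C)$.

Extend scalars to the completion of $O^G$, which is the ring of even power series in two variables. By Nakayama's lemma, the MCM modules $\mathcal M$ and $\mathcal M^\vee=\Hom_O(\mathcal M,\omega)$ are generated by invariants. So are $O$ and $\omega$. The generic fiber of the quotient map is a single orbit. Hence a torsion-free module $\mathcal M'$ generated by invariants equals $O\otimes_{O^G}\mathcal M'^G$ modulo torsion.

The indecomposable reflexive $O^G$-modules are $O^G$ and the module $\omega^G$ of odd series. The reflexive hull of $\mathcal M^G$ therefore gives an inclusion $\mathcal M\subset\widetilde{\mathcal M}=O^a\oplus\omega^b$, which is an equality away from the central character. Dually, $\omega^a\oplus O^b=\widetilde{\mathcal M}^\vee\subset\mathcal M^\vee$. The invariants of the smaller module are reflexive, so the two modules have the same invariants. Thus they are equal, and $\mathcal M=\widetilde{\mathcal M}$.

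Finally, the idempotent defining $\Pi$ also acts on $\mathcal N$ through $\T_\zeta(F)$, and $\Pi L\ne0$. By Morita equivalence, the completions of $\mathcal N$ and $\mathcal M$ are non-zero multiples of the same module. The Krull--Schmidt theorem concludes the proof.
\end{proof}

\subsection{The syzygies of the sphere}
On $G^{2g}\times\g$, consider the invariant function
$$f(\rho,\xi)=\tfrac12\Tr(\mu(\rho))\Tr(\xi\mu(\rho))=\sum_{i=1}^3\xi_i\mu_i(\rho).$$
The $\mu_i$ come from $\C[G]^+\subset\B_\zeta^+$, so they annihilate $\T_\zeta(H)$ and $\T_\zeta(W)$. Multiplication by the $\mu_i$ gives an equivariant map
$$\iota:\ \g\otimes\T_\zeta(M_0)\longrightarrow H_1(C_\zeta)=(J_{H,\zeta}\cap J_{W,\zeta})/J_{H,\zeta}J_{W,\zeta}.$$

\begin{proposition}\label{prop:syzygy}
The cokernel of $\iota$ has no trivial composition factor.
\end{proposition}

To prove this, form the Koszul algebra $D_\zeta\otimes\bigwedge(\iota_1,\iota_2,\iota_3)$, with $\partial\iota_i=\mu_i$. Resolve $\T_\zeta(W)$ by an equivariant differential graded module $\mathcal P$ over it. To do so, start from the empty skein and repeatedly kill finite-dimensional $U_\zeta$-modules of cycles. Then truncate in degree $\ell$. By Proposition \ref{prop:complex}(3), the terms are finite projective over $D_\zeta$.

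The complex $C'=\T_\zeta(H)\otimes_{D_\zeta}\mathcal P$ is quasi-isomorphic to $C_\zeta$, compatibly with weights. Put
$$\K=\Bigl(\Pi C'\otimes\C[\g],\ \partial+\sum\xi_i\iota_i\Bigr),$$
where the $\xi_i$ have cohomological degree $2$. This is a $G$-equivariant complex, since $f$ vanishes on $Y\times\g$. The local cohomology of $\C[\g]$ at $0$ lies in degree $3$. It is spanned by the monomials with all exponents negative, the first of which has degree $-6$. Therefore $H^{-4}(\RG_{\xi=0}\K)=\Pi\operatorname{coker}\iota$, and we have an exact sequence
\begin{equation}\label{eq:tate}
H^{-5}(\{\xi\ne0\},\K)\longrightarrow\Pi\operatorname{coker}\iota\longrightarrow H^{-4}(\K).
\end{equation}
We will show that the outer terms have no invariants.

Let $J\to\g\setminus0$ be the group scheme of centralizers in $G$. It is smooth and commutative of relative dimension one. Let $\Theta=\Hom(H_1(M),J)$, the scheme of pairs $(\rho,\xi)$ with $\xi\ne0$ fixed by $\rho$. It is smooth over $\g\setminus0$ of relative dimension $t$.

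\begin{lemma}\label{lem:free}
On $Y\times(\g\setminus0)$, the cohomology of $\K$ is a vector bundle on $\Theta$.
\end{lemma}
\begin{proof}
Since $\Pi C'$ is a summand of $C'$, we may omit $\Pi$. Work in the completed local ring $\widehat Q$ of $G^{2g}\times\g$ at a point $(\rho,\xi)$ with $\rho\in\Rep(M)$ and $\xi\ne0$. By Proposition \ref{prop:azumaya}, $\T_\zeta(H)$ and $\T_\zeta(W)$ are Morita equivalent to $\widehat Q/f$-modules $\mathcal M_H$ and $\mathcal M_W$.

Let $\MF$ denote the matrix factorization of $f$ attached to such a module \cite{Eis}. With degrees taken modulo $2$, we must compute the homology of $\mathcal M_H\otimes\MF(\mathcal M_W)$. This is the stable Tor of the two modules over $\widehat Q/f$, which can be computed from either side.

We have $\mathcal M_H=\widehat Q/(\beta)$, where $\beta_1,\dots,\beta_{3g}$ are the coordinates of the logarithms of the meridians. Expanding the commutators gives $f=\sum\alpha_j\beta_j$. Modulo $\beta$, the $\alpha_j$ are the coordinates of the vectors $\operatorname{Ad}_{\rho(a_i)}^{-1}\xi-\xi$, where the $a_i$ generate $\pi_1H$. So $(\alpha,\beta)$ is the ideal of $\Theta_H=\Hom(\pi_1H,J)$, and $df$ vanishes on $\Theta_H$. If $(\rho,\xi)\notin\Theta$, some $\alpha_j$ is a unit and the stable Tor is zero. So assume that $(\rho,\xi)\in\Theta$.

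The ideal of $\Rep(W)$ is generated by some coordinates $\gamma_j$ and by the vectors $x_i\times y_i$, one for each boundary torus on which $\rho$ is central. By (S1), Lemma \ref{lem:N} and Krull--Schmidt, $\mathcal M_W$ is a sum of tensor products of $\widehat Q/(\gamma)$ with one factor $O$ or $\omega$ for each such torus. Expanding the commutators in generators adapted to $W$ gives
$$f=\sum v_i\cdot(x_i\times y_i)+\sum\gamma_j\gamma_j',$$
where the value of $v_i$ at our point is a non-zero multiple of $\xi$. After applying a matrix of $\mathrm{GL}_3(\widehat Q)$ to both $x_i$ and $y_i$, the $i$-th term becomes $x_{i2}y_{i3}-x_{i3}y_{i2}$.

By \eqref{eq:HB}, the factorization of this term attached to $O$ is, up to a trivial summand, the matrix $\left(\begin{smallmatrix}x_{i2}&y_{i2}\\x_{i3}&y_{i3}\end{smallmatrix}\right)$ with its adjugate. For $\omega$ we get the transpose. Up to a shift, both are the Koszul factorization of $(x_{i2},x_{i3})$. So we may replace $\mathcal M_W$ by the ring of the smooth subscheme
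$$\Omega=\{x_{i2}=x_{i3}=\gamma_j=0\},\qquad\dim\Omega=3g+t+3 .$$

The vanishing of $df$ on $\Theta_H$ shows that $x_{i2},x_{i3}\in(\alpha,\beta,\gamma)$. Since $J$ is commutative, it follows that $\Omega\cap\Theta_H=\Theta$ as schemes. This is smooth of codimension $3g$ in $\Omega$.

It remains to restrict the Koszul factorization of $(\alpha,\beta)$ to $\Omega$, where $\sum\alpha_j\beta_j=0$; compare \cite{PV}. The linear parts of $(\alpha,\beta)$ embed the normal space of $\Theta$ as a maximal isotropic subspace of $\C^{6g}$. So after exchanging some $\alpha_j$ with $\beta_j$, which only shifts the factorization, the $\beta_j$ form a regular sequence defining $\Theta$. Then $\alpha$ is a skew-symmetric matrix times $\beta$. Conjugating by the exponential of the corresponding $2$-form turns the factorization into the Koszul complex of $\beta$. Its homology is the ring of $\Theta$.
\end{proof}

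\begin{lemma}\label{lem:weights}
For $i=0,1$, the cohomology of $\RG_{z^-=0}(C_\zeta|_{Y_i})$ has weights $\ge-iN$. Its part of weight $-iN$ lies in cohomological degree $-i$. The symmetric statement holds for $z^+$.
\end{lemma}
\begin{proof}
There are $g-i$ coordinates $z^-_j$ on $Y_i$. The local cohomology of the structure sheaf lies in degree $g-i$ and has weights $\ge(g-i)N$. Its lowest weight part is free of rank one over $\TT^g\cap Y_i$. With \eqref{eq:weights}, where now $r=0$, this gives the first claim.

It also identifies the part of weight $-iN$ with the weight $-gN$ part of $C_\zeta|_{\TT^g\cap Y_i}$, shifted by $g-i$. That weight needs a factor $V\otimes V$ from every handle, so it occurs only in homological degrees $[g,g+s]$. This complex is exact outside $\Hom(\pi_1M,\TT)$, which has codimension $g-t=s$ in $\TT^g$. So its homology lies in degree $g$.
\end{proof}

\begin{lemma}\label{lem:odd}
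We have $H^j(\{\xi\ne0\},\K)=0$ for odd $j$.
\end{lemma}
\begin{proof}
Restrict $\K$ to non-zero diagonal $\xi$. By Lemma \ref{lem:free}, restriction commutes with cohomology, and the cohomology is supported on $z^+=z^-=0$. So it is unchanged by $\RG_{z^-=0}$. Filter by powers of $\xi$; this filtration is finite in each degree. Lemma \ref{lem:weights} shows that the weights are $\ge0$, and that weight $0$ occurs only in even degrees. Symmetrically, the weights are $\le0$. So the cohomology is even, and $\TT$ acts trivially on it.

Let $\mathcal H$ be the cohomology of $\K$, viewed as a quasi-coherent sheaf on $\g\setminus0$. It is flat by Lemma \ref{lem:free}. Over the dense set of semisimple $\xi$ it is even, with trivial action of $J$. By flatness the same holds everywhere.

The fibers of the smooth map $\det:\g\setminus0\to\C$ are the orbits of $G$. So $\mathcal H$ descends to a flat module over $\C[\det]$. As the structure sheaf of $\g\setminus0$ has cohomology only in degrees $0$ and $2$, so does $\mathcal H$. The hypercohomology spectral sequence concludes the proof.
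\end{proof}

\begin{lemma}\label{lem:low}
We have $H^j(\K)^G=0$ for $j\le-4$.
\end{lemma}
\begin{proof}
By the filtration by powers of $\xi$, depth estimates for $C_\zeta$ also hold for $\K$. The irreducible part of $\Rep(M)$ has dimension at most $t+3$, hence codimension at least $\ell-3$. So over the irreducible locus, $\K$ has cohomology only in degrees $\ge-3$.

Next consider $\K_1=\K|_{Y_1}$. The reducible locus of $Y_1$ is the union of $Z_+=\{z^-=0\}$ and $Z_-=\{z^+=0\}$. The set $Z_+\cap Z_-\cap\Rep(M)$ has codimension at least $\ell-2$ in $Y_1$. So $\RG_{Z_+\cap Z_-}\K_1$ lies in degrees $\ge-2$.

Let $\xi_-,\xi_0,\xi_+$ be coordinates on $\g$ of weights $-N,0,N$. Over $Y_1$, any fixed vector $\xi$ is diagonal. So by Lemma \ref{lem:free} we may replace $\K_1$ by its local cohomology along $\xi_-=0$. This replaces $\C[\g]$ by $\xi_-^{-1}\C[\xi_-^{-1},\xi_0,\xi_+][-1]$. That module has weights $\ge N$, and its weight $N$ part lies in degrees $\ge-1$.

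Bound the order of the pole in $\xi_-$, filter by powers of $\xi$, and pass to the limit. Lemma \ref{lem:weights} then shows that $(\RG_{Z_+}\K_1)^\TT$ lies in degrees $\ge-2$. The same holds for $Z_-$. By Mayer--Vietoris, $(\RG_{Z_+\cup Z_-}\K_1)^\TT$ lies in degrees $\ge-3$. Together with the irreducible case, this shows that $\K_1^\TT$ does too.

Thus for $j\le-4$ the module $H^j(\K)^G$ is supported on the central characters, and it equals $H^j(\RG_{\widetilde Z}\K)^G$, with $\widetilde Z$ as in Section \ref{sec:genus}. This vanishes, since $\widetilde Z\cap\Rep(M)$ has codimension at least $\ell-1$.
\end{proof}

Proposition \ref{prop:syzygy} follows from \eqref{eq:tate}, Lemmas \ref{lem:odd} and \ref{lem:low}, and (Q2).

\subsection{Absence of torsion}
Write $\T=\T(M_0)$, and let $\T[h]$ be the kernel of $h$ on it.

\begin{lemma}\label{lem:invariants}
We have $\T=\T^U\oplus\T'$, where $\T'$ is the submodule generated by the non-zero weight spaces. The summand $\T^U$ is torsion-free.
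\end{lemma}
\begin{proof}
If $N=1$, all non-zero quantum integers are units, and the decomposition comes from complete reducibility. If $N>1$, then $E$, $F$ and $K-1$ kill $\T$ by \eqref{eq:transparent}. So $h$ kills the non-zero weight spaces, and $\T'$ is a $G$-module without invariants. For $x$ of weight $0$, the vector $hx$ is invariant. The quotient $(Rx+\T')/Rhx$ is a $G$-module containing $\T'$. Splitting it gives $x\in\T^U+\T'$.

As $\T(H)$ and $\T(W)$ are torsion-free, there is an equivariant surjection $H_1(C_\zeta)\to\T[h]$. It sends the common reduction of $j_H\in J_H$ and $j_W\in J_W$ to $(j_H-j_W)/h$.

Lift $\mu_i$ to $y\in\B^+$. By \eqref{eq:moment}, for the class of $\mu_ix$ we may take $j_H=yx$ and $j_W=yx-\phi(y)\cdot x$. Here $\phi(y)\in hU^+$ by (S3). So the image of $\iota$ maps into $U^+\T\subset\T'$. Hence $\T^U[h]$ is a quotient of $\operatorname{coker}\iota$, and it vanishes by Proposition \ref{prop:syzygy}.
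\end{proof}

It remains to prove that the natural map $\sigma:\Sk_R(M)\to\T^U$ is injective. We need one computation in the skein algebra of the torus.

\begin{lemma}\label{lem:lower}
Let a simple closed curve $m$ have the eigenvalue $\lambda+\lambda^{-1}$ on a module over $\Sk_\zeta(T^2\times I)$, where $\lambda^2\ne1,q^2$. Then it also has the eigenvalue $\lambda q^{-1}+\lambda^{-1}q$.
\end{lemma}
\begin{proof}
Use the product to sum formula of \cite{FG}, with $m=(1,0)_T$ and $e_k=(k,1)_T$. Let $x$ be an eigenvector. From $e_km=A^{-1}e_{k+1}+Ae_{k-1}$ we get $e_kx=A^k(\lambda^kx_++\lambda^{-k}x_-)$ for some vectors $x_\pm$. From $me_k=Ae_{k+1}+A^{-1}e_{k-1}$ we get $mx_-=(\lambda q^{-1}+\lambda^{-1}q)x_-$.

Suppose that $x_-=0$. Then $e_je_{k+1}x=A\lambda e_je_kx$ for all $j,k$. Expanding this for $(j,k)=(0,0)$ and $(1,-1)$ gives
$$A(\lambda-\lambda^{-1})x=\bigl(A^{-1}(1,2)_T-A\lambda(0,2)_T\bigr)x=A^{-3}\lambda^2(\lambda-\lambda^{-1})x .$$
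So $\lambda^2=q^2$, a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
On the monomial basis of $\Oq$, the Haar functional takes the values $0$ and $1/[k]$, up to units. If $N=1$, it is therefore defined over $R$. Then $C^U$ is a direct summand of $C$, and $\sigma$ is injective.

Let $N>1$. Quantum integers have at most simple zeros, so $h$ times the Haar functional lies in $U$. It maps $C$ to $C^U$ and induces a $U$-invariant map $\tau:\T\to\Sk_R(M)$. We have $\tau\sigma=h$ and $\tau(\T')=0$, and $\sigma\tau=h$ on $\T^U$. So $h$ kills $\ker\sigma$, and Lemma \ref{lem:invariants} gives $\ker\sigma\cap\operatorname{im}\tau=0$.

Let $\Sk^\red(M)$ be the quotient of $\Sk_R(M)$ by the skeins that contain the Jones--Wenzl projector on $N-1$ strands. Pull this projector to the marking and cut it there. This exhibits such a skein as the image of the coevaluation vector under a $U$-map $\St\otimes\St\to\T(H)$. That vector lies in the image of $h$ times the Haar functional, because the quantum dimension $\pm[N]$ of $\St$ is a uniformizer. So these skeins lie in $\operatorname{im}\tau$, and
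\begin{equation}\label{eq:embed}
\ker\sigma\ \text{ embeds in }\ \Sk^\red(M).
\end{equation}

The module $\Sk^\red(M)$ is a quotient of $\Sk_\zeta(M)$. By \eqref{eq:cheb} it is supported on the central characters. If $M$ is a rational homology sphere, Proposition \ref{prop:complex}(4) thus shows that $\ker\sigma$ maps to zero in $\Sk^\red(M)$. This last statement needs no hypothesis on $X_G(M)$. It settles the case $t=0$.

In general $b_1(M)=t$, so there are slopes $m_1,\dots,m_t$ whose Dehn filling $\widehat M$ is a rational homology sphere. Suppose that $\ker\sigma\ne0$. It is a module over $\Sk_\zeta(\partial M\times I)$, and by \eqref{eq:embed} it is killed by each $S_{N-1}(m_i)$. So the $m_i$ are diagonalizable on it, with eigenvalues $\lambda+\lambda^{-1}$, where $\lambda=\pm q^j$ and $0<j<N$. If $4\mid n$ we may always take the sign to be negative. Applying Lemma \ref{lem:lower} repeatedly on each torus, we find $0\ne x\in\ker\sigma$ with $m_ix=\varepsilon_i\delta x$. Here $\varepsilon_i=\pm1$, and all $\varepsilon_i=1$ if $4\mid n$.

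If $n$ is odd, use in (S2) a spin structure restricted from $\widehat M$. Then $T_N(m_i)$ acts as $-\Tr\rho(m_i)$, and it acts on $x$ by $-2\varepsilon_i$. As $x\ne0$ in $\Sk^\red(M)$, there is a homomorphism $\chi:\pi_1M\to\{\pm1\}$ with $\chi(m_i)=\varepsilon_i$. Multiplying each link by its value under $\chi$ is an automorphism of $\Sk_R(M)$. It preserves the torsion submodule, which is $\ker\sigma$. So in all cases we may assume that $m_ix=\delta x$ for every $i$.

The image of $x$ in $\Sk_R(\widehat M)$ lies in the kernel of the map $\sigma$ of $\widehat M$. So it vanishes in $\Sk^\red(\widehat M)$. By the handle slide property \cite[Chapter 13]{Lic}, inserting the Kirby color $\sum_{j=0}^{N-2}S_j(\delta)S_j(m_i)$ on every slope defines a map $\Sk^\red(\widehat M)\to\Sk^\red(M)$. It sends the image of $x$ to
$$\Bigl(\sum_{j=1}^{N-1}[j]^2\Bigr)^{t}x .$$
This is non-zero by \eqref{eq:embed}, since the $[j]$ are non-zero real numbers at $\zeta$. This contradiction shows that $\sigma$ is injective.

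By Lemma \ref{lem:invariants}, $\Sk_R(M)$ is torsion-free. Together with Proposition \ref{prop:genus} and Section \ref{sec:large}, this proves the theorem.
\end{proof}

\end{document}
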